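\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BF}{{\mathbb F}} \newcommand{\BQ}{{\mathbb Q}} \newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CD}{{\mathcal D}} \newcommand{\CO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}} \newcommand{\fb}{{\mathfrak b}} \newcommand{\fd}{{\mathfrak d}}
\newcommand{\fe}{{\mathfrak e}} \newcommand{\fn}{{\mathfrak n}} \newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}} \newcommand{\fs}{{\mathfrak s}}
\newcommand{\ord}{{\mathrm{ord}}} \newcommand{\Sel}{{\mathrm{Sel}}} \newcommand{\Fr}{{\mathrm{Fr}}}
\newcommand{\tr}{\operatorname{tr}} \newcommand{\La}{L^{(alg)}}
\newcommand{\sy}[1]{\langle #1\rangle}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

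\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section] \newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition} \newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark} \newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the exact $2$-adic valuation of central $L$-values of quadratic twists over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every isogeny class of modular elliptic curves over a totally real field contains a curve with the following property. For a positive proportion of its quadratic twists, the $2$-adic valuation of the algebraic central $L$-value is exactly that of the product of the Tamagawa factors, plus a constant. In particular, a positive proportion of the twists have analytic rank $0$. The same holds for Hilbert newforms of parallel even weight and trivial character whose coefficient field embeds in $\BQ_2$. For the generic curves with one rational point of order $2$, we also reduce the $2$-part of the Birch--Swinnerton-Dyer formula for a positive proportion of twists to a single instance.
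\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a modular elliptic curve over a totally real field $F$, and let $E^{(d)}$ be its twist by $F(\sqrt d)$. At an odd prime $\fq$ of good reduction which ramifies in $F(\sqrt d)$, the Tamagawa factor of $E^{(d)}$ is $\#E(F_\fq)[2]$. The conjecture of Birch and Swinnerton-Dyer therefore predicts a lower bound for the $2$-adic valuation of the algebraic part of $L(E^{(d)},1)$. Whenever this bound can be shown to be attained, the $L$-value is non-zero.

Cai, Li and Zhai \cite[Theorem 1.1]{CLZ} showed this in the following situation. Take $F=\BQ$ and $E$ optimal with odd Manin constant, and suppose that $E(\BQ)[2]\cong\BZ/2\BZ$ and $\ord_2(L(E,1)/\Omega_E)=-1$. If $M$ is a product of $r$ distinct good primes $q\equiv1 \bmod 4$ with $\ord_2\#E(\BF_q)=1$, then the algebraic part of $L(E^{(M)},1)$ has valuation $r-1$. These $M$ have density zero. Our aim is an exact valuation for a positive proportion of all twists, over any totally real field, with no condition on the Manin constant, the torsion or the initial $L$-value.

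It costs nothing to work with a Hilbert cuspidal newform $f$ over $F$ of parallel weight $2k\ge2$ and trivial central character. We assume throughout that \emph{the field $K$ generated by its Hecke eigenvalues $a_\fp$ is embedded in $\BQ_2$}, which is no restriction for elliptic curves. Write $|\fa|$ for the norm of an ideal. Let $\rho:G_F\to\mathrm{GL}_2(\BZ_2)$ be the representation with trace $a_\fp$ and determinant $|\fp|^{2k-1}$ at the arithmetic Frobenius $\Fr_\fp$. We choose the lattice so that the reduction $\bar\rho$ is trivial, if this is possible. For an elliptic curve, this means passing to an isogenous curve with full rational $2$-torsion when there is one. Define the \emph{weight} of $\gamma\in G_F$, and of a square-free ideal $\fd$ prime to $2$ and the level, by
$$
\tau(\gamma)=\dim_{\BF_2}\ker(\bar\rho(\gamma)-1),\qquad \tau(\fd)=\sum_{\fp\mid\fd}\tau(\Fr_\fp).
$$

Let $S$ be a finite set of places containing those dividing $2\infty$ and the level. A \emph{family} $\CD$ is the set of $d\in F^\times/F^{\times2}$ with a given image in $\prod_{v\in S}F_v^\times/F_v^{\times2}$. The root number of $f\otimes\chi_d$ is constant on $\CD$, and we suppose that it is $+1$. For $d\in\CD$, let $\fd$ be the product of the primes outside $S$ which ramify in $F(\sqrt d)$, and put
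$$
\La(d)=|\fd|^{k-1/2}L(f\otimes\chi_d,k)/\Omega .
$$
Infinitely many of the numerators are non-zero \cite{FH}, and we take $\Omega$ to be one of these. Then $\La(d)\in K$ by \cite{Sh78}. For an elliptic curve, $2^{\tau(\fd)}$ is the product of the Tamagawa factors of $E^{(d)}$ outside $S$.

\begin{thm}\label{Main}
There is an integer $\mu$ such that
\begin{equation}\label{bound}
\ord_2\La(d)\ge\tau(\fd)+\mu
\end{equation}
for all but finitely many $d\in\CD$, and such that, for all large $X$,
$$
\#\{d\in\CD:\ |\fd|\le X,\ \ \ord_2\La(d)=\tau(\fd)+\mu\}\gg X .
$$
\end{thm}

We call $d$, or $\fd$, \emph{minimal} if equality holds in \eqref{bound}. Changing a family at one real place changes its root number, so families of root number $+1$ always exist.

\begin{cor}\label{Cor}
We have $L(f\otimes\chi,k)\ne0$ for a set of quadratic characters $\chi$ of positive lower density, when they are ordered by the norm of the conductor. In particular, every modular elliptic curve over a totally real field has a positive proportion of quadratic twists of analytic rank $0$.
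\end{cor}

Our other results concern a modular $E/F$ with $E(F)[2]\cong\BZ/2\BZ$. Put $E'=E/E(F)[2]$, and assume that
\begin{equation}\label{unb}
F(E[2])\ \text{and}\ F(E'[2])\ \text{are distinct quadratic extensions of}\ F.
\end{equation}
Let $\mathcal S$ be the set of primes $\fq\notin S$ with $\ord_2(1+|\fq|-a_\fq)=1$. The next theorem has the shape of \cite[Theorem 1.1]{CLZ}, with a preliminary twist in place of the hypotheses on the Manin constant and the $L$-value.

\begin{thm}\label{Explicit}
Assume \eqref{unb}. There are a minimal $d_0\in\CD$ and a finite set of places $\Sigma$ with the following property. If $F(\sqrt M)/F$ is split at $\Sigma$ and is ramified at exactly $r$ primes, all in $\mathcal S$, then
$$
\ord_2\La(d_0M)=\ord_2\La(d_0)+r<\infty .
$$
\end{thm}

\begin{thm}\label{BSD}
Assume \eqref{unb}. Let $\CD^*$ be the set of minimal $d\in\CD$ with $\fd\ne1$ and $\Sel_2(E^{(d)})\cong\BZ/2\BZ$. Then $\CD^*$ has positive lower density in $\CD$. For $d\in\CD^*$, the curve $E^{(d)}$ has rank and analytic rank $0$, and $\Sha(E^{(d)})[2^\infty]=0$. If the $2$-part of the Birch--Swinnerton-Dyer formula holds for one $d\in\CD^*$, then it holds for all of them.
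\end{thm}

\begin{remark}
We do not compute $\mu$, whereas the special hypotheses of \cite{CLZ} give the constant explicitly. This is why one instance of the formula is assumed in Theorem \ref{BSD}. Nor do we prove that $\La(d)\neq0$ for almost all $d\in\CD$, as Goldfeld's conjecture predicts, or treat coefficient fields with no embedding in $\BQ_2$.
\end{remark}

For $F=\BQ$, the theorem of \cite{CLZ} was extended by Zhai \cite{Zhai} and by Adachi, Nomoto and Shii \cite{ANS}, again with exact valuations on sets of density zero. Ono and Skinner \cite{OS} obtained $\gg X/\log X$ non-vanishing twists of any newform of even weight and trivial character, and the power of the logarithm can often be lowered (see \cite{KN}). Recently OpenAI \cite{OA1,OA2}, using Smith's theorem on Selmer coranks \cite{Smith}, announced Goldfeld's conjecture for elliptic curves over $\BQ$, together with the $2$-part of the Birch--Swinnerton-Dyer formula in corank at most one. See also Burungale and Tian \cite{BT}. For elliptic curves over $\BQ$ these results are much stronger than Corollary \ref{Cor}. In rank zero they rest on Kato's Euler system, which is not available over a general $F$. We use no Euler system, and no result from these papers.

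We do use several earlier ideas. Multiplying a form of half-integral weight by a theta series, in order to bring in Galois representations modulo $2$, is due to Ono and Skinner. The normalisation at the least value of $\ord_2\La(d)-\tau(\fd)$, the trace identities, and contraction and deletion rules of the kind in Proposition \ref{local} occur for elliptic curves over $\BQ$ in \cite{OA1,BT}. There the lower bound \eqref{bound} comes from Kato's classes or Heegner points; in Section 3 we derive it from the rules themselves. Our main step is to show that the distance from a minimal twist tends to decrease when a random prime is adjoined. It is modelled on the Markov chains for Selmer ranks of Swinnerton-Dyer \cite{SD} and Klagsbrun, Mazur and Rubin \cite{KMR}. Under \eqref{unb} a separate argument is needed, because the $2$-Selmer rank is then large for half of the twists \cite{KL}.

\section{Forms of half-integral weight}

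Enlarging $S$ cuts $\CD$ into finitely many families, and on each of them it changes $\tau(\fd)$ and $\ord_2\La(d)$ by constants. So it suffices to prove the theorems for large $S$. We assume that $S$ contains the primes dividing the different, and that its primes generate the narrow class group. After twisting $f$ by an $S$-unit, we may assume that the elements of $\CD$ are totally positive.

The letter $\Sigma$ denotes a finite set of places containing $S$, and $\Sigma\cup\fa$ is obtained by adding the primes dividing $\fa$. Let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. Let $W_\Sigma$ be its largest quotient of exponent $2$, written additively, and let $[\fn]\in W_\Sigma$ be the Artin symbol. By class field theory, $W_\Sigma$ is the cokernel of the injective map $\CO_\Sigma^\times/\CO_\Sigma^{\times2}\to\prod_{v\in\Sigma}F_v^\times/F_v^{\times2}$, and has dimension $\#\Sigma$. This has three consequences.
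\begin{itemize}
\item The map $d\mapsto\fd$ identifies $\CD$ with the square-free ideals prime to $S$ in one class $w_0\in W_S$.
\item For $\fq\notin\Sigma$, the kernel of $W_{\Sigma\cup\fq}\to W_\Sigma$ has order $2$. It is the image of inertia at $\fq$.
\item Let $\fd=\fe\fn$, with $\fe$ fixed and supported on $\Sigma$, and $\fn$ prime to $\Sigma$. Then $[\fn]\in W_\Sigma$ and the square classes of $d$ at $\Sigma$ determine each other.
\end{itemize}

We use Waldspurger's theorem in the following form. Ideals of $\CO_S$ are identified with ideals prime to $S$, and functions of ideals vanish on non-integral ones.

\begin{prop}\label{Wald}
After enlarging $S$, there are a ray class character $\omega$ unramified outside $S$, and a function $b$ on ideals supported on the class $w_0$, with the following properties.
\begin{enumerate}
\item $b(\fn)^2=\omega(\fn)c(\fn)^2$, where the $c(\fn)\in K$ have bounded denominators and $c(\fd)^2=\La(d)$.
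\item For $\fp\notin S$,
\begin{equation}\label{hecke}
b(\fn\fp^2)=\omega(\fp)\big(a_\fp-\chi_\fn(\fp)|\fp|^{k-1}\big)b(\fn)-\omega(\fp)^2|\fp|^{2k-1}b(\fn/\fp^2).
\end{equation}
Here $\chi_\fn(\fp)=0$ if $\fp\mid\fn$, and otherwise $\chi_\fn(\fp)=\chi_d(\fp)$, where $\fd$ is the square-free part of $\fn$.
\item If $C$ is a coset of a small compact open subgroup of $\prod_{v\in\Sigma,\,v\nmid\infty}F_v^\times$, then
$$
g_C(z)=\sum_{\xi\in F\cap C,\ \xi\gg0}b(\xi\CO_S)e^{2\pi i\tr(\xi z)}
$$
is a cusp form of parallel weight $k+\frac12$ with level supported on $\Sigma$.
\end{enumerate}
\end{prop}

For $F=\BQ$ see \cite{W81}. In general, the translation from the adelic statements is as follows. Waldspurger \cite{W91} attaches to $f$ and $\CD$ a holomorphic cuspidal representation of the metaplectic group, unramified outside $S$ (see \cite[Theorem 3.2]{BM}). Let $\omega$ be a character of finite $2$-power order extending its central sign, and add the conductor of $\omega$ to $S$. By the uniqueness of Whittaker models, the $\xi$-th coefficient of a vector spherical outside $S$ is a Kirillov function at $S$ times a factor $b(\xi\CO_S)$. All compactly supported Kirillov functions occur, which gives (3), and (2) is the Hecke relation. The formula for $|b(\fd)|^2$ is \cite[Theorem 4.3]{BM}. Finally, the Galois action on Fourier coefficients \cite{Sh87} and multiplicity one show that $b/\sqrt\omega$ can be scaled to take values in the real field $K$, with bounded denominators.

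The signs of the $c(\fn)$ will never matter. Put $v(\fn)=\ord_2c(\fn)\in\BZ\cup\{\infty\}$.

A \emph{slice} is a triple $x=(\Sigma,\fe,w)$, where $\fe$ is square-free and supported on $\Sigma\setminus S$, and $w\in W_\Sigma$ lifts $w_0+[\fe]$. The \emph{ideals of $x$} are the square-free $\fn$ prime to $\Sigma$ with $[\fn]=w$. Let $v(x)$ be the least value of $v(\fe\fn)$ on them. For any $\fn$ prime to $\Sigma$, put $c_x(\fn)=c(\fe\fn)$ if $[\fn]=w$, and $c_x(\fn)=0$ otherwise. By \eqref{hecke}, all values of $c_x$ have valuation at least $v(x)$.

\begin{lem}\label{symbol}
Suppose $v(x)\ge m$. For $j\ge0$ there are unique continuous functions $\sy{\gamma_1,\dots,\gamma_j}=\sy{\gamma_1,\dots,\gamma_j}^m_x$ from $G_\Sigma^j$ to $\BF_2$ such that
$$
\sy{\Fr_{\fp_1},\dots,\Fr_{\fp_j}}=2^{-m}c_x(\fp_1\cdots\fp_j)\bmod 2
$$
for distinct primes $\fp_i\notin\Sigma$. They are symmetric, are class functions in each variable, and satisfy
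\begin{equation}\label{trace}
\sy{\gamma,\gamma',\dots}=\sy{\gamma\gamma',\dots}+\sy{\gamma\gamma'^{-1},\dots},\qquad
\sy{\gamma,\gamma,\dots}=\tr\bar\rho(\gamma)\sy{\dots}.
\end{equation}
\end{lem}

We call them the \emph{symbols of level $m$}. Dots stand for further variables, the same in each term.

\begin{proof}
Let $\theta(z)=\sum_{\alpha\in\CO_F}e^{2\pi i\tr(\alpha^2z)}$, so that $\theta\equiv1\bmod2$. On each ray class to a large modulus supported on $\Sigma$, the values of $c_x$ are, up to signs and a common root of unity, the coefficients of some $g_C$. The form $g_C\theta$ has weight $k+1\ge2$. It is invariant under totally positive units close to $1$ at $\Sigma$, since these are squares, and so it is a component of an adelic Hilbert cusp form. Restrict its coefficients to $C$, and sum over the ray classes. We obtain a finite sum
$$
A(\fn)=\sum_\pi\alpha_\pi a_\pi(\fn)\equiv c_x(\fn)\pmod{2^{m+1}\BZ_2},
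$$
where the $a_\pi$ are the eigenvalue systems of cusp forms of weight $k+1$ unramified outside $\Sigma$. Let $\rho_\pi$ be their $2$-adic representations \cite{Car,Tay}, and put
\begin{equation}\label{extend}
A(\gamma_1,\dots,\gamma_j)=\sum_\pi\alpha_\pi\prod_i\tr\rho_\pi(\gamma_i).
\end{equation}
By Chebotarev's theorem, $2^{-m}A\bmod2$ is the required function.

Let $R$ be the $\BZ_2$-algebra of functions of $\pi$ generated by all $t(\gamma)=\tr\rho_\pi(\gamma)$ and $D(\gamma)=\det\rho_\pi(\gamma)$. It is spanned by products of traces of symmetric powers, and these are limits of functions $a_\pi(\fn)$. So $r\mapsto2^{-m}\sum\alpha_\pi r(\pi)$ maps $R$ to $\BZ_2$. Divide $R$ by the largest ideal on which this map is even. For $\fp\nmid\fn$, \eqref{hecke} gives $c_x(\fn\fp^2)\equiv(a_\fp+1)c_x(\fn)$ and $c_x(\fn\fp^4)\equiv c_x(\fn)$ modulo $2^{m+1}$. Hence in the quotient, with $a=\tr\bar\rho(\gamma)$,
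$$
t^2+D=a+1,\qquad t^4+t^2D+D^2=1,\qquad\text{and so}\qquad t^2D=a .
$$
If $a=0$, then $t^2=0$ and $D=1$. If $a=1$, then $D^2=1$ and $\bar\rho(\gamma^3)=1$, so $D(\gamma)=D(\gamma^3)=1$. Thus $D=1$ and $t^2=a$ in all cases. Now \eqref{trace} follows from $t(\gamma)t(\gamma')=t(\gamma\gamma')+D(\gamma')t(\gamma\gamma'^{-1})$.
\end{proof}

We shall often use the first identity of \eqref{trace} in the form
\begin{equation}\label{square}
\sy{\alpha^2h,\dots}+\sy{h,\dots}=\sy{\alpha,\alpha h,\dots}.
\end{equation}

Let $\fq\notin\Sigma$. The two \emph{successors} of $x$ at $\fq$ are $x^\pm=(\Sigma\cup\fq,\fe\fq,w^\pm)$, where $w^\pm$ are the lifts of $w+[\fq]$, in either order. In a decomposition group at $\fq$, let $\phi$ be any Frobenius element and $\sigma$ any element of inertia. Let $\eta$ be the non-zero homomorphism from the inertia group to $\BF_2$.

\begin{prop}\label{local}
\begin{enumerate}
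\item If $v(x^+)\ge m$, $v(x^-)\ge m+1$ and $\eta(\sigma)=1$, then
\begin{equation}\label{R1}
\sy{\sigma,\dots}^{m+1}_{x^-}=\sy{\dots}^m_{x^+}.
\end{equation}
\item Suppose that $\tau(\fq)>0$, $v(x)\ge m$ and $v(x^\pm)\ge m+1$. Let $\sy{\ }'$ be the sum of the symbols of level $m+1$ of $x^+$ and $x^-$. Then
\begin{gather}
\sy{\gamma\sigma\phi,\dots}'+\sy{\gamma\phi,\dots}'=\eta(\sigma)\sy{\gamma,\dots}^m_x,\label{R2}\\
\sy{\phi,\dots}'=\tfrac12(1+|\fq|-a_\fq)\sy{\dots}^m_x.\label{R3}
\end{gather}
\end{enumerate}
\end{prop}

\begin{proof}
Put $q=|\fq|$, $n=q^{k-1}$ and $\beta=\omega(\fq)(a_\fq-n)$. Let $\varpi\gg0$ generate $\fq\CO_\Sigma$, and let $U$ replace the $\xi$-th coefficient of a form by its $\varpi\xi$-th coefficient. For each coset $C$ used for $x$ above, set
$$
h(z)=(g_C|U)(z)-\beta g_{C\varpi^{-2}}(\varpi z).
$$
Then
$$
h(z)\theta(\varpi z)=\big(g_C(z)\theta(\varpi^2z)\big)|U-\beta\,(g_{C\varpi^{-2}}\theta)(\varpi z).
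$$
At $\fq$, the form $g_C(z)\theta(\varpi^2z)$ is invariant under $\Gamma_0(\fq^2)$, and $U$ lowers this level. So $h(z)\theta(\varpi z)$ is invariant under $\Gamma_0(\fq)$ at $\fq$.

As before, divide by a root of unity, restrict to the coset $C\varpi^{-1}$, and sum over the ray classes. Then $h(z)$ and $h(z)\theta(\varpi z)$ give $K$-valued functions $h$ and $B$ on the ideals prime to $\Sigma$. For $\fn$ prime to $\Sigma\cup\fq$, put $h_j(\fn)=h(\fq^j\fn)$ and $B_j(\fn)=B(\fq^j\fn)$. With $\chi=\chi_{\fe\fn}(\fq)$, relation \eqref{hecke} gives, up to signs,
\begin{equation}\label{hj}
h_0=c_x(\fq\fn),\quad h_1=n(1-\chi)c_x(\fn),\quad h_2=nc_x(\fq\fn),\quad h_3=n(a_\fq-n\chi-nq)c_x(\fn).
\end{equation}
For $j\ge4$, $h_j$ is an integral combination of $h_{j-2}$ and $h_{j-4}$.

Write $B_j=\sum_\pi\alpha_{\pi,j}a_\pi$, and extend it as in \eqref{extend}. At $\fq$, each $\pi$ is unramified or an unramified twist of the Steinberg representation. In the second case $\alpha_{\pi,j}=u^j\alpha_{\pi,0}$ with $u=a_\pi(\fq)$. By \cite{Car}, $\rho_\pi$ is then upper triangular on the decomposition group, with unramified diagonal characters taking the values $qu$ and $u$ at $\phi$. Hence $(\rho_\pi(\sigma)-1)\rho_\pi(\phi)=u(\rho_\pi(\sigma)-1)$. In both cases $t(\sigma)=2$ and $t(\phi)\alpha_{\pi,2}=\alpha_{\pi,3}+D(\phi)\alpha_{\pi,1}$. We obtain the exact identities
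\begin{gather*}
B_0(\sigma,\dots)=2B_0(\dots),\\
B_0(\gamma\sigma\phi,\dots)-B_0(\gamma\phi,\dots)=B_1(\gamma\sigma,\dots)-B_1(\gamma,\dots),\\
B_2(\phi,\dots)=B_3(\dots)+(D(\phi)B_1)(\dots).
\end{gather*}

Multiplication by $\theta(\varpi z)$ preserves the class of an index modulo $\fq$. So $B_0\equiv h_0\bmod 2^{v(x^\pm)+1}$ on the class $w^\pm$, for each sign separately. The first identity now gives \eqref{R1}.

Under the hypotheses of (2), $a_\fq$ is even and every $h_j$ is divisible by $2^{m+1}$. Thus $B_j\equiv h_j\bmod2^{m+2}$. The value of $\chi$ distinguishes the two lifts of $w$ to $W_{\Sigma\cup\fq}$. By \eqref{hj}, $2^{-m-1}B_1$ reduces to $\sy{\ }^m_x$ on one lift and to $0$ on the other. So the second identity gives \eqref{R2}. By the proof of Lemma \ref{symbol}, $D(\phi)$ acts trivially on this reduction. The third identity then gives \eqref{R3}, because
$$
(a_\fq-n\chi-nq)+(1-\chi)\equiv a_\fq-1-q\pmod4 .\qedhere
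$$
\end{proof}

\section{Integrality at 2}

Let $N$ be the kernel of $\bar\rho$, in whichever group $G_\Sigma$ is being considered. Let $N^2$ and $N^4$ be the closed subgroups generated by its squares and its fourth powers. We have
\begin{equation}\label{weights}
\tau(\gamma\gamma')\ge\tau(\gamma)+\tau(\gamma')-2,\qquad \tau(\gamma)\equiv\delta(\gamma)\bmod2,
\end{equation}
where $\delta:W_S\to\BF_2$ comes from the sign character of $\mathrm{GL}_2(\BF_2)\cong S_3$. In particular, the weights of the ideals of a slice all have the same parity.

For a slice $x=(\Sigma,\fe,w)$ and a square-free $\fa$ prime to $\Sigma$, let $\sy{\fa;\gamma_1,\dots,\gamma_j}^m$ be the sum of the symbols of the slices $(\Sigma\cup\fa,\fe\fa,w')$, over all lifts $w'$ of $w+[\fa]$. It is defined when $v(\fe\fn)\ge m$ for all ideals $\fn$ of $x$ divisible by $\fa$.

We call an ideal $\fn$ of $x$ \emph{rigid at level $m$} if the following holds for every ideal $\fn'$ of $x$ which is divisible by all but at most two of the primes of $\fn$:
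\begin{itemize}
\item $v(\fe\fn')\ge m-1$;
\item $v(\fe\fn')\ge m$ if $\tau(\fn')\ge\tau(\fn)-2$, except possibly when $\fn'$ is just $\fn$ with two primes of positive weight deleted.
\end{itemize}

\begin{lem}\label{rigid}
Let $\fn$ be rigid at level $m$, and let $\fp\mid\fn$. On the elements of weight $\tau(\fp)$, the function $\sy{\fn/\fp;\gamma}^m$ factors through $G_\Sigma/N^4$. This group is finite.
\end{lem}

\begin{proof}
Let $\fq\mid\fn/\fp$. If $\tau(\fq)=0$, the function equals $\sy{\fn/\fp\fq;\Fr_\fq,\gamma}^m$, which is unramified at $\fq$. If $\tau(\fq)>0$, then \eqref{R2} gives
$$
\sy{\fn/\fp;\gamma\sigma\phi}^m+\sy{\fn/\fp;\gamma\phi}^m=\eta(\sigma)\sy{\fn/\fp\fq;\gamma}^{m-1}.
$$
When $\tau(\gamma\phi)=\tau(\fp)$, we have $\tau(\gamma)\ge\tau(\fp\fq)-2$ by \eqref{weights}, so the right side vanishes by rigidity. This holds for every decomposition group, so the function factors through $G_\Sigma$.

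For $u\in N$, \eqref{trace} gives $\sy{u^2,\dots}=\sy{u,u,\dots}=0$. So by \eqref{square} every symbol is unchanged when a variable is multiplied by $u^4$. Finally, $N/N^4$ is a pro-$2$ group with finite Frattini quotient $N/N^2$, and finitely generated groups of exponent $4$ are finite by Sanov's theorem \cite[\S18.3]{Hall}.
\end{proof}

\begin{thm}\label{lower}
For any choice of the lattice $\rho$, the function $2v(\fd)-\tau(\fd)$ is bounded below on $\CD$.
\end{thm}

\begin{proof}
For $s$ of the parity of the weights in $\CD$, put $m_s=\min\{v(\fd):\tau(\fd)\ge s\}$. Suppose the theorem is false. Then $2m_s-s$ is unbounded below, while $v$ is bounded below. So there are arbitrarily large $s$ at which $2m_s-s$ is smaller than at both $s-2$ and $s-4$. With $m=m_s$, this says that
$$
m_{s-2}\ge m,\qquad m_{s-4}\ge m-1 .
$$
Choose $\fd$ with $\tau(\fd)\ge s$ and $v(\fd)=m$. It is rigid at level $m$ in the slice $(S,1,w_0)$. If $s$ is large, two primes $\fp,\fq$ of $\fd$ of positive weight have conjugate Frobenius elements in $G_S/N^4$. By Lemma \ref{rigid} and \eqref{R3},
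$$
1=\sy{\fd/\fp;\Fr_\fp}^m=\sy{\fd/\fp;\phi}^m\equiv\frac{1+|\fq|-a_\fq}{2}\cdot\frac{c(\fd/\fp\fq)}{2^{m-1}}\pmod2 .
$$
If $\tau(\fq)=2$, the first factor is even, since $4\mid\det(1-\rho(\phi))$. If $\tau(\fq)=1$, the second is even, since $\tau(\fd/\fp\fq)\ge s-2$. This is a contradiction.
\end{proof}

We define $\mu$ to be the least value of $2v(\fd)-\tau(\fd)$ for $\fd\ne1$. This proves \eqref{bound}. From now on we only use slices with $(\fe,w)\ne(1,0)$, so that $\fd=1$ never occurs. Put
$$
m(\fd)=\tfrac12(\mu+\tau(\fd))\in\BZ .
$$
Then $v(\fd)=m(\fd)$ if $\fd$ is minimal, and $v(\fd)\ge m(\fd)+1$ otherwise. In particular,
\begin{equation}\label{heavy}
\sy{\gamma_1,\dots,\gamma_j}^m_x=0\quad\text{if}\quad\tau(\fe)+\textstyle\sum_i\tau(\gamma_i)>2m-\mu .
\end{equation}

\section{Adjoining a prime}

A \emph{completion} of $x=(\Sigma,\fe,w)$ is an ideal $\fn$ of $x$ such that $\fe\fn$ is minimal. In this section we compare the completions of $x$ with those of its successors. Put $\Gamma_\Sigma=G_\Sigma/N^2$, and let $V=N/N^2$, an $\BF_2$-vector space. We recall that a non-zero polynomial function of degree at most $i$ on an affine space over $\BF_2$ is non-zero on a proportion at least $2^{-i}$ of the points.

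\begin{lem}\label{pair}
Let $y=(\Sigma,\fe,w)$ satisfy $v(y)\ge m$, and let $\tau(\fe)+\tau(\gamma)+\tau(\gamma')=2m-\mu$. Assume that $\tau(\gamma)\ge\max(1,\tau(\gamma'))$, and that $\bar\rho(\gamma)=\bar\rho(\gamma')$ if both weights are $1$. Then $u\mapsto\sy{u\gamma,u\gamma'}^m_y$ is a polynomial function on $V$ of degree at most $\tau(\gamma)$.
\end{lem}

\begin{proof}
By \eqref{square} and \eqref{heavy}, the function depends only on $u\bmod N^2$. Let $H$ be the group generated by $N$ and $\gamma$; all its elements have positive weight. Put $h=\gamma^{-1}\gamma'$. For $\alpha,\alpha'\in H$ and $h'\in Nh$,
$$
\sy{\alpha,\alpha h'}+\sy{\alpha,\alpha\alpha'^2h'}=\sy{\alpha,\alpha',\alpha'h'\alpha}=0,
$$
because the last triple has weight greater than $\tau(\gamma)+\tau(\gamma')$. By \eqref{square}, it follows that $\lambda(z)=\sy{zh}+\sy{h}$ is a homomorphism on the closed subgroup generated by the squares in $H$. Our function is $\lambda((u\gamma)^2)$.

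If $\tau(\gamma)=1$, then $\lambda(u^2)=\sy{u,uh}=0$ for $u\in N$, by \eqref{heavy}. Since $u\mapsto(u\gamma)^2$ is affine on $V$, so is our function. If $\tau(\gamma)=2$, then $H=N$, and $\lambda$ is invariant under conjugation by $N$, since $\lambda(\alpha^2)$ depends only on $\alpha\bmod N^2$. So $N/\ker\lambda$ is a central extension of $V$ by a group of order at most $2$, and its squaring map is a quadratic form.
\end{proof}

Suppose that the image of $\bar\rho$ has order $2$. Write $\rho=\left(\begin{smallmatrix}*&\rho_{12}\\2\rho_{21}&*\end{smallmatrix}\right)$. Then $\rho_{12}\bmod 2=\delta$, and $\delta'=\rho_{21}\bmod2$ is the corresponding character for the neighbouring lattice. It is non-zero by our choice of lattice. Computing $\det(1-\rho)$ gives
\begin{equation}\label{mod4}
1+|\fq|-a_\fq\equiv2\delta(\fq)\delta'(\fq)\pmod4 .
\end{equation}
We say that $f$ is \emph{unbalanced} if the image of $\bar\rho$ has order $2$ and $\delta\ne\delta'$, and \emph{balanced} in all other cases. For an elliptic curve, being unbalanced is condition \eqref{unb}.

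\subsection{The balanced case}
An ideal has \emph{type} $(i,j)$ if it has $i$ primes of weight $2$ and $j$ of weight $1$. Its \emph{cost} is
$$
2i+\sum_{l=1}^j\min(1,l/J),\qquad J=96 .
$$
Let $\Psi(x)$ be the least cost of a completion of $x$, and suppose it is finite. A completion is \emph{optimal} if it has cost $\Psi(x)$, has $i$ as large as possible subject to this, and, when $\bar\rho$ is irreducible over $\BF_2$, has exactly one prime of weight $0$. When $\bar\rho$ is reducible there are no primes of weight $0$.

\begin{lem}\label{optimal}
\begin{enumerate}
\item An ideal $\fn$ of $x$ of cost $\Psi(x)$ is rigid at level $m(\fe\fn)$, even without the exception allowed in the definition. Whether it is a completion depends only on the Frobenius classes of its primes in $\Gamma_\Sigma$.
\item Optimal completions exist, and they have $j\le J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\fn'$ be obtained by replacing at most two primes of $\fn$ by some ideal. If $\tau(\fn')\ge\tau(\fn)$, there is nothing to prove. Otherwise, by parity, a factor of weight $4$, $3$ or $2$ has been replaced by one of weight at most $2$, $1$ or $0$ respectively. In each case the cost drops, so $v(\fe\fn')\ge m(\fe\fn')+1$. This proves rigidity. The second assertion follows from Lemma \ref{rigid}, \eqref{square} and \eqref{heavy}, on changing one prime at a time.

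(2) By (1), the symbols of level $m(\fe\fn)$ obtained by freeing two primes of total weight at most $2$ are defined. The second identity of \eqref{trace} lets us append two primes of weight $0$, if there are any. The first lets us merge two such primes into one, which has weight $0$ by \eqref{heavy}. If $j>J$, conjugate the Frobenius elements of two primes of weight $1$ so that they have the same image under $\bar\rho$. Then \eqref{trace} merges them into a prime of weight $2$. This preserves the cost and increases $i$.
\end{proof}

For two primes $\fp,\fp'$ of an optimal completion $\fn$, we shall apply Lemma \ref{pair} to
\begin{equation}\label{y}
y=(\Sigma',\fe\fn/\fp\fp',[\fp\fp']).
\end{equation}
Here $\Sigma'$ is $\Sigma\cup(\fn/\fp\fp')$, enlarged by auxiliary primes so that $[\fp\fp']\ne0$. Then $1$ is not an ideal of $y$. By Lemma \ref{optimal}, $v(y)\ge m(\fe\fn)$, unless $\bar\rho$ is irreducible and both primes have weight $2$. We never use that case.

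\begin{lem}\label{step}
Let $w\ne0$, let $(i,j)$ be the type of an optimal completion $\fn$, and let $\fq\notin\Sigma$.
\begin{enumerate}
\item If $\tau(\fq)=0$, both $x^\pm$ have completions of type $(i,j)$.
\item If $\tau(\fq)=1$, both $x^\pm$ have completions of type $(i,j+1)$.
\item If $\tau(\fq)=2$, then $\min\Psi(x^\pm)\le\Psi(x)$ and $|\Psi(x^+)-\Psi(x^-)|\le2$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{optimal} we may assume $\fq\nmid\fn$. Put $m=m(\fe\fn)$.

(1) We have $\sy{\fn;\phi,\phi}^m=1$ by \eqref{trace}. So $\fe\fn\fq\fp$ is minimal whenever $\Fr_\fp$ is close to $\phi$ in $G_{\Sigma\cup\fn}$. Both classes $w^\pm$ occur for $\fn\fp$.

(2) Suppose first that $\delta=\delta'$. The successors of $(\Sigma\cup\fn,\fe\fn,0)$ have valuation at least $m+1$, by parity. By \eqref{R3} and \eqref{mod4}, $\sy{\phi}'=\sy{\sigma\phi}'=1$, as required.

In the remaining case the image of $\bar\rho$ is $S_3$. Free the prime of weight $0$ in $\fn$, and apply \eqref{R2} with $\gamma$ its Frobenius element. As $\tau(\gamma\phi)=1$, one successor has a completion $\fn'$ of type $(i,j+1)$. The slice $(\Sigma\cup\fn',\fe\fn',[\fq])$ has valuation $m+1$, since its ideals have odd weight. For this slice $\sy{\phi,\gamma,\gamma}=\sy{\phi}=1$. So we may append to $\fn'$ two primes of weight $0$, chosen to give either class $w^\pm$.

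(3) Since $w\ne0$, there is a prime $\fp\mid\fn$. Consider the successors of $(\Sigma\cup(\fn/\fp),\fe\fn/\fp,[\fp])$. If one of them has an ideal $\fs$ giving valuation at most $m$, then \eqref{bound} forces $\tau(\fp)=2$ and $\tau(\fs)=0$, and $\fs\fn/\fp$ is a cheaper completion of $x^+$ or $x^-$. Otherwise \eqref{R2} applies with $\gamma=\Fr_\fp$, and gives a completion of type $(i,j)$ of $x^+$ or $x^-$.

Now let $\fn'$ be any completion of one successor, say $x^+$, and put $m'=m(\fe\fq\fn')$. The successors of $(\Sigma\cup\fn',\fe\fn',[\fq])$ have valuation at least $m'$, and one of them attains $m'$ at the ideal $1$. If the other also attains $m'$, it does so at an ideal $\fs$ of weight $0$. If not, \eqref{R1} shows that it attains $m'+1$ at a prime $\fs$ of weight $2$. In both cases $\fn'\fs$ completes $x^-$.
\end{proof}

\begin{prop}\label{drift}
Let $w\ne0$. Choose $\fq$ at random with $\Fr_\fq$ uniformly distributed in $\Gamma_\Sigma$, and let $x'$ be either successor with probability $\frac12$. Then $\Psi(x')\le\Psi(x)+Z$, where $|Z|\le2$ and $Z$ has mean at most $-1/48$ if $\Psi(x)\ge J+4$.
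\end{prop}

\begin{proof}
By Lemma \ref{step} we can always take $Z\le 2$. Suppose $\Psi(x)\ge J+4$, and let $\fn$ be optimal of type $(i,j)$, so that $i\ge2$. We may take $\fn$ prime to $\fq$ without changing its Frobenius classes. If $\tau(\fq)=0$, take $Z=0$.

Let $\tau(\fq)=1$. If $j\le1$, we can take $Z=2/J$. If $j\ge2$, apply Lemma \ref{pair} to two primes of weight $1$. After conjugation $\phi=u\gamma$ with $u$ uniform in $V$, and $\sy{u\gamma,u\gamma'}=1$ with probability at least $\frac12$. In that event, by Lemma \ref{optimal}, we may replace $\fp$ by $\fq$ itself, and $\fp'$ by any prime in the class of $u\gamma'$. So both successors have completions of type $(i,j-1)$. Otherwise they have completions of type $(i,j+1)$. Thus the conditional mean of $Z$ is at most $2/J$ for every $j$.

Let $\tau(\fq)=2$. Take $\fp$ of weight $2$. Take $\fp'$ of weight $0$ if $\bar\rho$ is irreducible, and any other prime of $\fn$ if not. In \eqref{y}, arrange also that $\fq\notin\Sigma'$ and $[\fp\fp'\fq]\ne0$. Put $m=m(\fe\fn)$, $h=\Fr_\fp^{-1}\Fr_{\fp'}$ and
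$$
\beta(\alpha)=\sy{\alpha,\alpha h}^m_y\qquad(\alpha\in N).
$$
By Lemmas \ref{pair} and \ref{optimal}, $\beta$ is a non-zero function of degree at most $2$ on $V\subset\Gamma_\Sigma$, independent of the auxiliary choices. Let $p\ge\frac14$ be the density of its support. If $\beta(\phi)=1$, we may replace $\fp$ by $\fq$ as before, and take $Z=-2$.

We claim that we can take $Z\le0$ whenever $\beta(\alpha\phi)\ne\beta(\alpha)$ for some $\alpha$. Suppose first that a successor of $y$ has an ideal $\fs$ giving valuation at most $m$. Then $\tau(\fs)\le\tau(\fp\fp')-2$. Equality holds, by parity and because $\fs\ne1$. So $\fs\fn/\fp\fp'$ completes one of $x^\pm$ with cost at most $\Psi(x)-2$, and the claim follows from Lemma \ref{step}(3). Otherwise \eqref{R2} applies to $y$. Take $\eta(\sigma)=1$, and put $P(a,b)=\sy{\alpha\sigma^a,\alpha h\sigma^b\phi}'$ for $a,b\in\{0,1\}$. Changing $b$ changes $P$ by $\beta(\alpha)$. Changing $a$ changes it by $\sy{\alpha\phi^{-1},\alpha h\phi}_y^m=\beta(\alpha\phi)$. Hence
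$$
P(0,0)+P(1,1)=P(1,0)+P(0,1)=1 .
$$
So both successors have completions of type $(i,j)$, which proves the claim.

The translations preserving $\beta$ form a subgroup of density at most $p$, because the support of $\beta$ is a union of its cosets. For $\phi$ in this subgroup, Lemma \ref{step}(3) allows $Z=0$ for one successor and $Z=2$ for the other. So the conditional mean of $Z$ is at most $-2p+p\le-\frac14$. Weight $2$ has probability at least $\frac16$, and $-\frac1{24}+\frac2J=-\frac1{48}$.
\end{proof}

\begin{lem}\label{density}
Suppose that $w\ne0$, and that $\delta(w)=1$ if $\delta\ne0$. Let an optimal completion have $\nu$ primes. Then the tuples in $\Gamma_\Sigma^\nu$ which give completions have density $\gg_\nu1/\#W_\Sigma$.
\end{lem}

\begin{proof}
Let $\gamma_1,\dots,\gamma_\nu$ be its Frobenius elements, with $\gamma_\nu$ of least weight. The hypotheses ensure that they generate $G_\Sigma/N$. Consider the set of $(u_i)\in V^\nu$ for which $(u_i\gamma_i)$ gives completions. Applying Lemma \ref{pair} to the pairs $(1,\nu),\dots,(\nu-1,\nu)$ in turn, we see that it has density at least $4^{1-\nu}$ in the subspace $\sum u_i=0$. By conjugation, it is stable under translating $u_i$ by $(\gamma_i-1)V$. So it has density at least $4^{1-\nu}$ in the subspace $\sum u_i\in\sum(\gamma_i-1)V$. The index of this subspace is the order of the coinvariants of $V$. This is $O(\#W_\Sigma)$, by the exact sequence $H_2(G_\Sigma/N,\BF_2)\to V_{G_\Sigma}\to W_\Sigma$.
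\end{proof}

\subsection{The unbalanced case}
The \emph{label} of a prime, or of an element of $W_\Sigma$, is its pair of values under $\delta,\delta'$, written $00$, $01$, $10$ or $11$. We call it \emph{inert} if $\delta=1$ and \emph{split} if $\delta=0$; the weights are $1$ and $2$. Let $e(\fd)$ be the number of primes of $\fd$ with label $01$, minus the number with label $10$. The weight for the neighbouring lattice is $\tau(\fd)-e(\fd)$. Theorem \ref{lower} for that lattice gives a constant $C_0$ such that
\begin{equation}\label{ratio}
e(\fd)\ge-C_0\quad\text{for all minimal }\fd .
\end{equation}

An ideal $\fn$ of $x$ composed of inert primes is rigid at level $m(\fe\fn)$, by parity and \eqref{bound}. If $\gamma$ is inert and $u$ is arbitrary, then $\tau(u)+\tau(u\gamma)=3$. So by Lemma \ref{rigid}, \eqref{square} and \eqref{heavy}, whether $\fn$ is a completion depends only on the classes $\gamma_1,\dots,\gamma_j\in W_\Sigma$ of its primes. Put $\Phi_x(\gamma_1,\dots,\gamma_j)=1$ if it is, and put $\Phi_x=0$ on all other inert tuples. We have three rules.
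\begin{enumerate}
\item[(A)] $\Phi_x(\gamma_1+u,\gamma_2+u,\dots)$ is an affine function of $u\in\ker\delta$.
\item[(B)] $\Phi_x(\gamma,\gamma,\dots)=\delta'(\gamma)\Phi_x(\dots)$.
\item[(C)] If $\fq$ is split, $\eta(\sigma)=1$ and $\Phi'=\Phi_{x^+}+\Phi_{x^-}$, then $\Phi'(\gamma+\sigma,\dots)+\Phi'(\gamma,\dots)=\Phi_x(\gamma+\phi,\dots)$.
\end{enumerate}
To see these, represent the dots by primes and absorb them into $\fe$. Then (A) is Lemma \ref{pair} for the slice \eqref{y}, all of whose ideals have weight at least $2$. Rule (B) is \eqref{R3} with \eqref{mod4}, and (C) is \eqref{R2}. In each case the required bounds on valuations follow from parity and \eqref{bound}.

\begin{proof}[Proof of Theorem \ref{Explicit}]
By \eqref{ratio}, we can choose a minimal $\fd_0\ne1$ with $e(\fd_0)$ least. Put $\Sigma=S\cup\fd_0$ and $x=(\Sigma,\fd_0,0)$. The set $\mathcal S$ consists of the primes of label $11$. So we must show that $\Phi_x(\gamma_1,\dots,\gamma_r)=1$ when the $\gamma_i$ have label $11$ and sum $0$. Then $r$ is even, and the case $r\le2$ follows from (B). By the choice of $\fd_0$, $\Phi_x$ vanishes if some entry has label $10$. So the affine function in (A) vanishes when $\delta'(u)=1$, and hence is constant on $\delta'(u)=0$. For $r\ge4$, take $u=\gamma_1+\gamma_3$. This makes two entries equal, and we conclude by (B) and induction.
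\end{proof}

For inert $\gamma_i$, put
$$
\Lambda_x(\gamma_1\cdots\gamma_l)=\Phi_x(\gamma_1,\dots,\gamma_l,\,w+\gamma_1+\dots+\gamma_l)
$$
if the last entry is inert, and $0$ if not. An affine function on the hyperplane $\delta=1$ extends uniquely to a linear form. So by (A) and (B), $\Lambda_x$ is a linear form on the algebra
$$
\mathcal A_\Sigma=\mathrm{Sym}(W_\Sigma)/(\gamma^2-\delta'(\gamma):\gamma\in W_\Sigma).
$$
For $z\in\mathcal A_{\Sigma\cup\fq}$, with its image in $\mathcal A_\Sigma$ denoted by the same letter, we have
\begin{equation}\label{transition}
\Lambda_{x^\pm}(z)=\Lambda_x(\phi z)\quad(\fq\text{ inert}),\qquad
\Lambda_{x^\pm}(\sigma z)=\Lambda_x(\phi z)\quad(\fq\text{ split},\ \eta(\sigma)=1).
\end{equation}
The first formula is immediate from the definition. For the second, write $\sigma=(\gamma+\sigma)+\gamma$ with $\gamma$ inert. Applying (C) in the first and the last variable gives $\Lambda_x((\gamma+\phi)z)+\Lambda_x(\gamma z)$.

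Let $I$ be the ideal generated by $\ker\delta'$. When $\Lambda_x\ne0$, let the \emph{depth} $\Delta(x)$ be the largest $n$ with $\Lambda_x(I^n)\ne0$. Let the \emph{length} $\ell(x)$ be the least $l$ such that $\Lambda_x$ is non-zero on a product of $l$ elements of $W_\Sigma$. If $\ell(x)=0$, then $w$ is inert and every prime of class $w$ is a completion.

\begin{lem}\label{depth}
Suppose $\Lambda_x\ne0$.
\begin{enumerate}
\item $\ell(x)-1\le\Delta(x)\le e(\fe)+C_0$.
\item If $\delta'(\fq)=1$, then $\Lambda_{x^\pm}\neq0$ and $\Delta(x^\pm)\ge\Delta(x)+e(\fq)$. If $\delta'(\fq)=0$, the same holds unless $[\fq]$ lies in a certain subspace of $\ker\delta'$ of codimension at least $\Delta(x)$.
\item If $\fq$ is inert, then $\ell(x^\pm)=\ell(x)-1$ unless $[\fq]$ lies in a certain subspace of $W_\Sigma$ of codimension at least $\ell(x)$. If $\fq$ has label $11$, then always $\ell(x^\pm)\le\ell(x)+1$.
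\end{enumerate}
\end{lem}

\begin{proof}
Fix $\epsilon$ with $\delta'(\epsilon)=1$. Then $\mathcal A_\Sigma$ is the tensor product of $\BF_2[\epsilon]/(\epsilon^2-1)$ and the exterior algebra of $\ker\delta'$. So, with $n=\Delta(x)$, there are $z_i\in\ker\delta'$ and $a\in\{0,1\}$ such that $\Lambda_x(\epsilon^az_1\cdots z_n)=1$. We may take $\epsilon$ and the $z_i$ inert, since the elements of label $10$ span $\ker\delta'$. This gives a completion by inert primes, at least $n$ of which have label $10$. Now (1) follows from \eqref{ratio}.

For (2), use \eqref{transition} and note that $\sigma\in I$. If $\delta'(\fq)=1$, then $\phi$ is a unit and the assertion is clear. If $\delta'(\fq)=0$, we may suppose $n\ge1$, and the assertion holds unless $\Lambda_x(\phi I^{n-1})=0$. Such $\phi$ form a subspace which meets the $n$-dimensional span of the $z_i$ only in $0$.

For (3), the restriction of $\Lambda_x$ to products of $\ell(x)$ elements is a non-zero alternating form, so its radical has codimension at least $\ell(x)$. The last assertion holds because $\phi^2=1$.
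\end{proof}

\section{Non-vanishing results}

We now build a slice by adjoining random primes to a fixed slice $x_0$, with data $\Sigma_0$ and $\fe_0$. All constants may depend on $f$, $\CD$ and $x_0$.

Let $L$ be the fixed field of $N$. Call a square-free ideal $\fb\ne1$ prime to $\Sigma_0$ \emph{bad} if some field between $F$ and $L$ has a Hecke character of order dividing $12$, unramified outside $\Sigma_0\cup\fb$ and ramified above each prime of $\fb$, whose $L$-function vanishes somewhere in the region $\mathrm{Re}\,s>1-\kappa$, $|\mathrm{Im}\,s|\le|\fb|$. Such a character has conductor of norm $O(|\fb|^6)$.

Over a fixed field, the $L$-functions of the primitive ray class characters with conductor of norm at most $Q$ have altogether $O((QY)^{C\kappa})$ zeros with $\mathrm{Re}\,s>1-\kappa$ and $|\mathrm{Im}\,s|\le Y$, for a constant $C$ and all $Q,Y\ge1$ \cite{Weiss,TZ}. So we can fix $\kappa>0$ such that
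\begin{equation}\label{bad}
\#\{\fb\text{ bad}:|\fb|\le Z\}\ll Z^{1/2}.
\end{equation}
Write $r(\fa)$ for the number of prime factors of $\fa$.

\begin{lem}\label{cheb}
Fix $A$. Let $\fa$ be square-free and prime to $\Sigma_0$, with no bad divisor, and suppose that $\log|\fa|\le(\log z)^A$ and $r(\fa)\le A\log\log z$. Then for each conjugacy class $\mathcal C$ of $\Gamma=\Gamma_{\Sigma_0\cup\fa}$,
$$
\#\{\fp:|\fp|\le z,\ \Fr_\fp\in\mathcal C\}=\frac{\#\mathcal C}{\#\Gamma}\,\mathrm{Li}(z)\big(1+O_A(1/\log z)\big).
$$
\end{lem}

\begin{proof}
By Kummer theory, $\#\Gamma\ll(\log z)^{O(A)}$. Take $\gamma\in\mathcal C$, and let $H$ be generated by $V$ and $\gamma$. The indicator function of $\mathcal C$ is induced from a class function on $H$. Since $[H:V]\le3$, each irreducible character of $H$ is linear or induced from $V$. The trivial character gives the main term. So it suffices to bound the sum over primes of each non-trivial linear character of $H$ or $V$ by $O(z/(\log z)^B)$, for every $B$.

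Let $\fb\mid\fa$ be the product of the primes above which the character ramifies, and let $B'$ be large. If $|\fb|\le(\log z)^{B'}$, use the Siegel--Walfisz theorem for number fields \cite{Gol}. Otherwise truncate the explicit formula at height $(\log z)^{B'}$. As $\fb$ is not bad, this gives the bound $(z^{1-\kappa}+z(\log z)^{-B'})(\log z)^{O(A)}$.
\end{proof}

\subsection{The random process}
Let \emph{block $t$} consist of the primes with $e^t<\log|\fp|\le e^{t+1}$. On it, $\sum1/|\fp|=1+O(e^{-t})$. In the unbalanced case we divide each block into four parts according to the label. Fix a large $t_0$, and let $T\to\infty$.

For each block, or part, with $t_0\le t<T$, choose independently a Poisson number with mean $\sum1/|\fp|$. Then, in an order to be specified, draw that many primes from it, independently and with probabilities proportional to $1/|\fp|$. After each draw, pass to one of the two successors by tossing a fair coin. At the end we allow a bounded number of \emph{extra steps}, with primes drawn in the same way from block $T$, possibly with restricted labels. The probability of ending at any given slice $(\Sigma_0\cup\fa,\fe_0\fa,w)$ is
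\begin{equation}\label{prob}
\ll \frac{1}{e^T\,2^{r(\fa)}\,|\fa|}.
\end{equation}

We declare \emph{failure} if a prime is repeated, if $\fa$ acquires a bad divisor, or if for some $t$ more than $2t$ primes are assigned to the blocks up to $t$. A given square-free $\fb$ divides the product of the ordinary draws with probability at most $1/|\fb|$. So by \eqref{bad} and the Poisson tail bound, the probability of failure is as small as we wish when $t_0$ is large. In the same way, the extra steps add $o(1)$ to it as $T\to\infty$.

Our orders will be such that, at a draw from block $t$, all earlier primes lie in blocks up to $2t$. So Lemma \ref{cheb} applies until failure. Given the past, the Frobenius class of the new prime is then uniform in $\Gamma_\Sigma$, or in the elements with the prescribed label, up to a factor $1+O(e^{-t})$.

Call a slice \emph{$C$-terminal} if, for some $1\le\nu\le C$, there is a set of density at least $1/(C\,\#W_\Sigma)$ in $\Gamma_\Sigma^\nu$ such that any $\nu$ distinct primes with Frobenius elements in this set form a completion.

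\begin{lem}\label{count}
Suppose that, for all large $T$, the process ends without failure in a given set of $C$-terminal slices with probability $\gg1$. Then these completions of these slices give $\gg X$ minimal ideals of norm at most $X$.
\end{lem}

\begin{proof}
The mean of $\log|\fa|$ is $O(e^T)$. So we may also require $\log|\fe_0\fa|\le C'e^T$, for a large constant $C'\ge 3$. Put $\varepsilon=1/(8C)$, and let $T$ be the largest integer with $C'e^T\le\varepsilon\log X$. By \eqref{prob}, the sum of $2^{-r(\fa)}|\fa|^{-1}$ over the slices in question is $\gg\log X$.

For each of them, take $\fp_1,\dots,\fp_{\nu-1}$ with norms in $(X^\varepsilon,X^{2\varepsilon}]$, and take $\fp_\nu$ with
$$
X^{2\varepsilon}<|\fp_\nu|\le X/|\fe_0\fa\fp_1\cdots\fp_{\nu-1}| .
$$
The upper limit is at least $X^{3/4}$. By Lemma \ref{cheb} and partial summation, there are $\gg X/(2^{r(\fa)}|\fa|\log X)$ such completions; tuples with a repeated prime are negligible. The ideal $\fe_0\fa\fp_1\cdots\fp_\nu$ determines the slice, since $\fe_0\fa$ is the product of its primes of norm at most $X^\varepsilon$. Summing over the slices proves the lemma.
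\end{proof}

We also need a standard estimate. Suppose that $0\le Y_{n+1}\le Y_n+Z_n$ with $|Z_n|\le2$, and that the conditional mean of $Z_n$ is at most $-c<0$ whenever $Y_n\ge C$. For small $\varepsilon>0$, expanding $e^{\varepsilon Z_n}$ gives $\vartheta<1$ with $\mathbb E\,e^{\varepsilon Y_{n+1}}\le\vartheta\,\mathbb E\,e^{\varepsilon Y_n}+O(1)$. Hence
\begin{equation}\label{foster}
\mathbb E\,e^{\varepsilon Y_n}\le\vartheta^ne^{\varepsilon Y_0}+O(1).
\end{equation}
We apply this conditionally on the Poisson numbers, putting $Y_n=0$ after failure.

\subsection{Proof of Theorem \ref{Main} in the balanced case}
Take a minimal $\fd\ne1$, and a large $\Sigma_0$ prime to $\fd$ with $[\fd]\ne0$. Put $x_0=(\Sigma_0,1,[\fd])$, so that $\Psi(x_0)<\infty$. Draw from the blocks in increasing order, and declare failure also if $w=0$ occurs. For this to happen at step $n$, the image of $w$ in $W_{\Sigma_0}$ must vanish, and the $n$ coins must take prescribed values. The total probability is therefore $O(1/\#W_{\Sigma_0})$, which is small.

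For large $t_0$, the error in Lemma \ref{cheb} does not destroy the negative mean in Proposition \ref{drift}. By \eqref{foster}, with probability at least $\frac12$ we end without failure at a slice with $\Psi=O(1)$. If $\delta\ne0$ and $\delta(w)=0$, take one extra step. With probability about $\frac12$ it makes $\delta(w)=1$, and $\Psi$ stays bounded. Lemma \ref{density} shows that the slice is then $C$-terminal for a fixed $C$, and Lemma \ref{count} completes the proof. \qed

\subsection{Proof of Theorem \ref{Main} in the unbalanced case}\label{process}
Take a minimal $\fd\ne1$, and put $x_0=(S\cup\fd,\fd,0)$. Then $\Lambda_{x_0}\ne0$ by (B). We draw the primes in two phases.

In the first phase, for $t=t_0,\dots,T-1$ in turn, we carry out \emph{stage $t$}. We first draw all remaining primes of label $01$ from the blocks up to $2t$. We then draw those of labels $00$ and $10$ from block $t$, and, if $t<T/2$, those of label $11$ from block $t$. In the second phase we draw the primes of label $11$ from the blocks $t\ge T/2$.

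Let $n_{01}(t)$ and $n_{10}(t)$ be the numbers of primes with these labels in the blocks up to $t$. Consider the following conditions on the Poisson numbers:
\begin{itemize}
\item $\sqrt T\le n_{01}(T-1)-n_{10}(T-1)\le2\sqrt T$;
\item $n_{01}(2t)-n_{10}(t)\ge\sqrt t$ for $t_0\le t<T/2$;
\item the second phase has at least $T/10$ steps.
\end{itemize}
By the central limit theorem, the probability of the first tends to an absolute constant $p_0>0$. The quantities in the other two have means about $t/4$ and $T/8$, so those conditions hold with probability close to $1$ when $t_0$ and $T$ are large. We assume all three.

Declare failure also if a prime with $\delta'=0$ lands in the subspace of Lemma \ref{depth}(2). Until this happens, $\Delta\ge\sqrt t$ at every such draw in stage $t$. So the probability of this failure is $O(\sum_{t\ge t_0}t\,2^{-\sqrt t})$. We fix $t_0$ so that all the losses together are less than $p_0/2$.

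At the end of the first phase, $\ell=O(\sqrt T)$ by Lemma \ref{depth}(1). In the second phase, each step increases $\ell$ by at most $1$, and decreases it with probability $1-O(2^{-\ell})$, by Lemma \ref{depth}(3). So \eqref{foster} shows that $\ell=O(1)$ at the end, with probability $\gg1$. Now take extra steps with inert primes. A proper subspace contains at most half of the inert elements. So while $\ell>0$, each step lowers $\ell$ with probability at least $\frac12-o(1)$. With probability $\gg1$ we therefore reach $\ell=0$. Such a slice is terminal with $\nu=1$, and Lemma \ref{count} completes the proof. \qed

\section{2-part of the Birch--Swinnerton-Dyer conjecture}

In this section we prove Theorem \ref{BSD}, by following the Selmer groups through the process of \S\ref{process}. Let $\psi:E\to E'$ be the $2$-isogeny and $\hat\psi$ its dual. A slice $x$ fixes the square classes of $d$ at $\Sigma$. Define
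$$
\Sel_2(x)\subset H^1(F,E[2]),\qquad \Sel_\psi(x),\ \Sel_{\hat\psi}(x)\subset\mathrm{Hom}(W_\Sigma,\BF_2)
$$
by the Kummer conditions of these twists at $\Sigma$, and the unramified conditions elsewhere. Put $s(x)=\dim\Sel_2(x)$. The conditions for $\Sel_2$ are self-dual, and those for $\psi$ and $\hat\psi$ are dual to each other. There is an exact sequence
\begin{equation}\label{descent}
0\to\BF_2\delta\to\Sel_\psi(x)\to\Sel_2(x)\to\Sel_{\hat\psi}(x).
\end{equation}
Call $x$ \emph{clean} if $\Sel_\psi(x)=\BF_2\delta$.

\begin{lem}\label{selmer}
\begin{enumerate}
\item $\dim\Sel_{\hat\psi}(x)-\dim\Sel_\psi(x)-e(\fe)$ is independent of $x$.
\item If $\fq$ has label $01$, then $\Sel_\psi(x^\pm)=\{\xi\in\Sel_\psi(x):\xi(\phi)=0\}$. If $x$ is clean, then so are $x^\pm$, unless $\delta'(\fq)=0$ and $\Sel_{\hat\psi}(x)$ vanishes at $\phi$.
\item Let $x$ be clean and $\fq$ inert. Then $s(x^\pm)\le s(x)+1$, and $s(x^\pm)=s(x)-1$ unless $[\fq]$ lies in a certain subspace of codimension $s(x)$.
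\item Let $x$ be clean and $s(x)\ge2$. For at least a quarter of the $\phi\in\Gamma_\Sigma$ of label $01$, we have $s(x^\pm)=s(x)-2$.
\end{enumerate}
\end{lem}

\begin{proof}
For a twist ramified at $\fq$, the Tamagawa factors of the two isogenous curves are $2^{2-\delta(\fq)}$ and $2^{2-\delta'(\fq)}$. So the local condition for $\psi$ has dimension $1-e(\fq)$, and (1) follows from the Greenberg--Wiles formula. This condition is zero for label $01$. For label $11$ it contains $\delta$, so it is the unramified line. For any label, if an element of $\Sel_{\hat\psi}(x)$ is non-zero at $\phi$, then global reciprocity shows that $\Sel_\psi(x^\pm)$ is unramified at $\fq$. This proves (2).

The Kummer condition in $H^1(F_\fq,E[2])$ for a ramified twist has dimension $\tau(\fq)$, and meets the unramified subspace trivially \cite[\S2]{MR}. So $s(x^\pm)\le s(x)+\tau(\fq)$. If $\Sel_2(x)$ maps onto the unramified subspace $E[2]/(\phi-1)$, reciprocity gives $s(x^\pm)=s(x)-\tau(\fq)$. For inert $\fq$, this map evaluates at $\phi$ the image of a class in $\Sel_{\hat\psi}(x)$. Now (3) follows from \eqref{descent}.

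For (4), take two independent classes. Write their restrictions to $N$ as pairs $(X_i,Y_i)$ of linear forms on $V$, where $Y_i$ is the coordinate in $E[2]/E[\psi]$. Conjugation by an inert $\gamma$ fixes $Y_i$ and sends $X_i$ to $X_i+Y_i$. It suffices to show that the quadratic form $X_1Y_2+X_2Y_1$ does not vanish identically on the hyperplane $\delta'=1$.

If $Y_1,Y_2$ are independent, then so are all four linear forms. The quadratic form then has rank $4$, and cannot vanish on a hyperplane. Otherwise, since $x$ is clean, we may assume that the first class maps to $\delta$ in $\Sel_{\hat\psi}(x)$, so that $Y_1=0$ and $Y_2\ne0$. The cocycle relation gives $X_1(\gamma^2)=1$, while $Y_2(\gamma^2)=\delta'(\gamma^2)=0$. Choose $u\in V$ with $Y_2(u)=\delta'(u)=1$. Then $X_1Y_2=1$ at $u$ or at $u\gamma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BSD}]
The elements of label $01$ span $\ker\delta$. So by Lemmas \ref{selmer}(2) and \ref{depth}(2), after adjoining finitely many primes of this label we may assume that $x_0$ is clean and $\Lambda_{x_0}\ne0$. Run the process of \S\ref{process}, and declare failure also if the slice ceases to be clean. By Lemma \ref{selmer}(1) and (2), a draw from block $t$ causes this with probability $O(2^{-\sqrt t})$, so the loss is again small.

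After the first phase $s=O(\sqrt T)$, by Lemma \ref{selmer}(1) and \eqref{descent}. By Lemma \ref{selmer}(3), the estimate \eqref{foster} applies to $s$ in the second phase, just as it does to $\ell$. Thus with probability $\gg1$ we reach a clean slice $x$ with $\ell(x)=0$ and $s(x)=O(1)$.

For such a slice, let $\fp$ be a prime of class $w$, and let $\fd=\fe\fp$. The Kummer class of the point of order $2$ is ramified at $\fp$, and spans the local condition there. By reciprocity, $\Sel_2(x)$ is trivial at $\fp$. Hence
\begin{equation}\label{last}
\dim\Sel_2(E^{(d)})=s(x)+1 .
\end{equation}
The root number is $+1$, so the $2^\infty$-Selmer corank of $E^{(d)}$ is even, by the $2$-parity theorem for curves with a rational $2$-isogeny \cite{DD}. By the Cassels--Tate pairing, $s(x)$ is even.

While $s(x)>0$, take extra steps with primes of label $01$. These keep the slice clean. By Lemma \ref{selmer}(4), with probability at least $\frac14-o(1)$, both successors have $s$ smaller by $2$. By (C) with one variable, one of the two successors still has $\ell=0$. So with probability $\gg1$ we end with $\ell=s=0$. Lemma \ref{count} and \eqref{last} now show that $\CD^*$ has positive lower density.

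For $d\in\CD^*$, the point of order $2$ accounts for the whole $2$-Selmer group. So $E^{(d)}(F)$ is finite and $\Sha(E^{(d)})[2]=0$. The reduction at a prime of $\fd$ has type $I_0^*$, so $E^{(d)}(F)[2^\infty]\cong\BZ/2\BZ$. The curves in the family are isomorphic to each other at every place of $S$. Hence their Birch--Swinnerton-Dyer periods are a constant times $|\fd|^{-1/2}$, and their Tamagawa products are a constant times $2^{\tau(\fd)}$. It follows that the analytic orders of $\Sha$ for two elements of $\CD^*$ have as their ratio a rational number of $2$-adic valuation $0$. This proves the last assertion.
\end{proof}

\section{Applications}

\subsection{Real quadratic fields}
Elliptic curves over real quadratic fields are modular \cite{FLS}, so Corollary \ref{Cor} holds for all of them. For $E:y^2=x(x^2+ax+b)$, condition \eqref{unb} says that none of $b$, $a^2-4b$ and $b(a^2-4b)$ is a square in $F$. For example, take $F=\BQ(\sqrt5)$ and
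$$
E:\ y^2=x\Big(x^2+x+\frac{1+\sqrt5}{2}\Big).
$$
The three elements have norms $-1$, $-19$ and $19$, so Theorems \ref{Explicit} and \ref{BSD} apply. This curve has multiplicative reduction at one prime above $19$ and good reduction at the other. So it has no complex multiplication, and it is not isogenous to a twist of a curve defined over $\BQ$. A positive proportion of its quadratic twists have rank $0$, analytic rank $0$, and trivial $2$-primary Tate--Shafarevich group.

\subsection{The cusp form of weight 12}
Let $f$ be the normalised cusp form of weight $12$ and level $1$. Its eigenvalues satisfy $a_p\equiv1+p\bmod4$ for odd $p$, so by \eqref{mod4} there is a lattice with $\bar\rho$ trivial. Theorem \ref{Main} gives a constant $\mu$ such that
$$
\ord_2\big(d^{11/2}L(f\otimes\chi_d,6)/\Omega\big)=2r(d)+\mu
$$
for a positive proportion of the positive square-free integers $d\equiv1\bmod8$.

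\begin{thebibliography}{99}
\bibitem{ANS} T. Adachi, K. Nomoto, R. Shii, \emph{The $2$-adic valuations of the algebraic central $L$-values for quadratic twists of weight $2$ newforms}, arXiv:2403.11474.
\bibitem{BM} E. M. Baruch, Z. Mao, \emph{Central value of automorphic $L$-functions}, Geom. Funct. Anal. 17 (2007); arXiv:math/0301115.
\bibitem{BT} A. Burungale, Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field}, arXiv:2611.11566.
\bibitem{CLZ} L. Cai, C. Li, S. Zhai, \emph{On the $2$-part of the Birch and Swinnerton-Dyer conjecture for quadratic twists of elliptic curves}, J. London Math. Soc. 101 (2020); arXiv:1712.01271.
\bibitem{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem{DD} T. Dokchitser, V. Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. reine angew. Math. 658 (2011).
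\bibitem{FLS} N. Freitas, B. Le Hung, S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).
\bibitem{FH} S. Friedberg, J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).
\bibitem{Gol} L. J. Goldstein, \emph{A generalization of the Siegel--Walfisz theorem}, Trans. Amer. Math. Soc. 149 (1970).
\bibitem{Hall} M. Hall, \emph{The theory of groups}, Macmillan, 1959.
\bibitem{KL} Z. Klagsbrun, R. Lemke Oliver, \emph{The distribution of $2$-Selmer ranks of quadratic twists of elliptic curves with partial two-torsion}, Mathematika 62 (2016).
\bibitem{KMR} Z. Klagsbrun, B. Mazur, K. Rubin, \emph{A Markov model for Selmer ranks in families of twists}, Compos. Math. 150 (2014).
\bibitem{KN} D. Kriz, A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.
\bibitem{MR} B. Mazur, K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010).
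\bibitem{OS} K. Ono, C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. 134 (1998).
\bibitem{OA1} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{The two-primary Birch--Swinnerton-Dyer formula in Selmer corank at most one}, preprint (2026), github.com/openai/math.
\bibitem{Sh78} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).
\bibitem{Sh87} G. Shimura, \emph{On Hilbert modular forms of half-integral weight}, Duke Math. J. 55 (1987).
\bibitem{Smith} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, preprint (2025).
\bibitem{SD} P. Swinnerton-Dyer, \emph{The effect of twisting on the $2$-Selmer group}, Math. Proc. Cambridge Philos. Soc. 145 (2008).
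\bibitem{Tay} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).
\bibitem{TZ} J. Thorner, A. Zaman, \emph{A unified and improved Chebotarev density theorem}, Algebra Number Theory 13 (2019).
\bibitem{W81} J.-L. Waldspurger, \emph{Sur les coefficients de Fourier des formes modulaires de poids demi-entier}, J. Math. Pures Appl. 60 (1981).
\bibitem{W91} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).
\bibitem{Weiss} A. Weiss, \emph{The least prime ideal}, J. reine angew. Math. 338 (1983).
\bibitem{Zhai} S. Zhai, \emph{The Birch--Swinnerton-Dyer exact formula for quadratic twists of elliptic curves}, arXiv:2102.11798.
\end{thebibliography}

\end{document}
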